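\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\hd}{\widehat\delta}
\newcommand{\hP}{\widehat\Psi}
\DeclareMathOperator{\Ai}{Ai}

\title{Creeping fronts and algebraic delays for Fisher--KPP
propagation around an unbounded convex obstacle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
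We locate the Fisher--KPP front generated by compactly supported data
outside an unbounded convex obstacle in the plane. The wall is
reflecting, and its curvature $\kappa$ satisfies a scale-invariant
regularity condition at infinity. Along the wall, we determine the
front position up to $o(1)$ and prove convergence to the minimal wave.
In the whole domain, we determine the arrival time $T(x)$ up to a
uniformly bounded error. With unit diffusion and $f'(0)=1$, the formula
implies
\[
 2T(x)=d(x)+2^{-1/3}\lambda\int\kappa^{2/3}\dd s+O(\log d(x)).
\]
Here $d$ is the geodesic distance, the integral runs over the boundary
arc of the shortest path, and $-\lambda$ is the first zero of $\Ai'$.
The delay can therefore be algebraic although the equation has constant
coefficients. Every exponent in $(0,1/3)$ occurs, and the delay is
always $o(d^{1/3})$. The parabola is the threshold shape. There the
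delay is logarithmic, with a coefficient that takes every value above
the free-space one as the aperture varies. No concavity of the reaction
is needed.
\end{abstract}

\section{Introduction and main results}\label{sec:intro}
A reflecting wall removes no individuals from a population, yet its
curvature can hold back an invasion by an unbounded amount. We examine
this effect for a Fisher--KPP front that enters the shadow of an
unbounded convex obstacle. The problem is to find the correction to
propagation at constant speed along shortest paths, and in particular
to decide whether that correction is still logarithmic.

The constant-speed rule is a standard description of populations that
meet obstacles. M\"obius, Murray and Nelson~\cite{MMN} used it to
interpret experiments on bacteriophage fronts. The mathematical theory
of KPP spreading in general Neumann domains was developed by
Berestycki, Hamel and Nadirashvili~\cite{BHN}, at the level of
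asymptotic speeds. Lou and Lu~\cite{LL} and Berestycki and
Graham~\cite{BG} studied spreading and traveling waves in cones and
half-spaces with absorbing boundaries.

Much finer information is available without obstacles. With unit
diffusion and $f'(0)=1$, the speed is $2$ by Aronson and
Weinberger~\cite{AW}. Bramson~\cite{Bramson} found the delay
$\frac32\log t$ on the line, and PDE proofs appear in
\cite{HNRR,NRR}. In the plane, G\"artner~\cite{Gartner} placed the
front at
\begin{equation}\label{eq:free}
 |x|=2t-2\log t+O(1),
\end{equation}
and Roquejoffre, Rossi and Roussier-Michon~\cite{RRR} proved that the
bounded term converges in each direction. To our knowledge, no
counterpart of these results was known when shortest paths follow a
curved boundary over an unbounded distance.

The linear form of the question belongs to diffraction theory. Waves
in the shadow of a smooth body are attenuated at a rate proportional
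to $\kappa^{2/3}$; see Fock~\cite{Fock} and Levy and
Keller~\cite{LK}. Hsu~\cite{Hsu} proved the corresponding short-time
expansion of the Neumann heat kernel between two fixed boundary
points. We take the boundary-layer equation \eqref{eq:fock} from this
theory and prove the estimates on it that we need.

Algebraic delays are known for KPP models with variable coefficients;
see \cite{MZ,NRRpower} for time-dependent diffusion. The closest work
is that of Berestycki, Geldbach and Pain~\cite{BGP} on planar branching
Brownian motion with an angle-dependent branching rate. They prove
tightness of the maximum around a centering whose polynomial term comes
from a transverse eigenvalue, and they predict a parameter-dependent
logarithm at the threshold of their model. In our problem the
transverse confinement is produced by the geometry alone.

We obtain the analogue of Bramson's convergence theorem along the wall
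and the analogue of \eqref{eq:free} in the entire domain. One formula
covers the algebraic regime, the logarithmic regime and the threshold
between them.

\subsection{The exterior problem}
Let $\cO\subset\R^2$ be a closed unbounded convex set with nonempty
interior and smooth connected boundary, and put
$\Omega=\R^2\setminus\cO$. Parametrize the wall $\partial\Omega$ by
arclength, $s\mapsto\gamma(s)$, $s\in\R$. Let $\nu$ be the unit normal
pointing into $\Omega$. Then $\nu'=\kappa\gamma'$, where $\kappa\ge0$
and $\int_\R\kappa\le\pi$. We assume that, for some $C_0,s_0>0$,
\begin{equation}\tag{H}\label{ass:H}
 \kappa(s)>0,\qquad
 |s\kappa'(s)|+|s^2\kappa''(s)|\le C_0\kappa(s)
 \qquad(|s|\ge s_0).
\end{equation}
No particular decay rate is prescribed. The condition allows powers of
$|s|$, logarithmic factors, and slow oscillation between different
powers.

We consider the solution of
\begin{equation}\label{eq:model}
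\begin{cases}
 u_t=\Delta u+f(u),&x\in\Omega,\ t>0,\\
 \partial_\nu u=0,&x\in\partial\Omega,\ t>0,\\
 u(0,\cdot)=u_0\in C_c(\overline\Omega),&0\le u_0\le1,\quad u_0\not\equiv0,
\end{cases}
\end{equation}
under the KPP hypotheses
\begin{equation}\tag{K}\label{ass:K}
 f\in C^2([0,1]),\quad f(0)=f(1)=0,\quad f'(0)=1,\quad f'(1)<0,
 \quad 0<f(v)\le v\ \text{on }(0,1).
\end{equation}
In particular $f(v)\ge v-C_fv^2$ for some $C_f>0$. The decreasing wave
of speed $2$ is normalized as in \cite[Section~1]{HNRR}:
\[
 U_*''+2U_*'+f(U_*)=0,\qquad U_*(-\infty)=1,\qquad
 U_*(z)\sim z\e^{-z}\quad(z\to+\infty).
\]
Each point of $\overline\Omega$ has a unique representation
$\gamma(s)+n\nu(s)$ with $n\ge0$. We write $u(t,s,n)$ for the solution
in these coordinates.

The obstacle enters the results through one linear problem on the
half-line. Set $k(t)=2\kappa(2t)$, and let $\psi$ be the bounded
solution of
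\begin{equation}\label{eq:fock}
 \psi_t=\psi_{nn}-k(t)\,n\,\psi\quad(n>0),\qquad
 \psi_n(t,0)=0,\qquad \psi(0,n)=\e^{-n^2}.
\end{equation}
This is the real form of Fock's equation. Define
\begin{equation}\label{eq:center}
 \Psi(t)=\psi(t,0),\qquad \phi(t,n)=\frac{\psi(t,n)}{\Psi(t)},\qquad
 m(t)=2t-\frac32\log t+\log\Psi(t).
\end{equation}
The width of the boundary layer is
\[
 \delta(t)=\left(\frac{k(t)}{2+2C_0}+t^{-3/2}\right)^{-1/3}\quad(t\ge1),
 \qquad \delta(t)=\delta(1)\quad(0\le t\le1).
\]
We also write $\hP(s)=\Psi(s/2)$ and $\hd(s)=\delta(s/2)$.

\subsection{Wall phase and arrival times}
\begin{theorem}[Convergence along the wall]\label{thm:wall}
Assume \eqref{ass:H} and \eqref{ass:K}. There is a constant $a>0$ such
that, for every $R>0$,
\[
 \sup_{\zeta\ge-R,\ 0\le n\le R\delta(t)}
 \Bigl|u\bigl(t,m(t)+\zeta,n\bigr)
       -U_*\bigl(\zeta-\log(a\phi(t,n))\bigr)\Bigr|\longrightarrow0
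 \qquad(t\to\infty).
\]
In particular, for $0<\upsilon<1$, the position
$X_\upsilon(t)=\sup\{s:u(t,s,0)\ge\upsilon\}$ satisfies
\[
 X_\upsilon(t)=m(t)+\log a+U_*^{-1}(\upsilon)+o(1).
\]
\end{theorem}

The shortest path in $\overline\Omega$ from $\gamma(0)$ to a point $x$
follows the wall up to some $\gamma(\sigma)$ and then a segment of
length $\ell\ge0$. The segment is tangent to the wall if $\sigma\ne0$.
We take $|\sigma|$ minimal and denote the length of the path by
$d(x)=|\sigma|+\ell$. Since the orientation of $\gamma$ can be
reversed, it suffices to treat $\sigma\ge0$.

\begin{theorem}[Arrival times in the whole domain]\label{thm:global}
Assume \eqref{ass:H} and \eqref{ass:K}. For $0<\upsilon<1$, let
$T_\upsilon(x)=\inf\{t>0:u(t,x)\ge\upsilon\}$. As $d(x)\to\infty$,
uniformly over all $x\in\overline\Omega$ with $\sigma\ge0$,
\begin{equation}\label{eq:global}
 2T_\upsilon(x)=d(x)+\frac32\log d(x)-\log\hP(\sigma)
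   +\frac12\log\left(1+\frac{\ell}{\hd(\sigma)^2}\right)+O(1).
\end{equation}
\end{theorem}
For bounded $\sigma$, this is the free-space law \eqref{eq:free}. In
the shadow, the third term is the loss accumulated along the wall. The
fourth accounts for spreading after the path has left it.

\subsection{The curvature law and the parabolic threshold}
Let $-\lambda$ be the first zero of $\Ai'$, so that
$\lambda=1.0187\ldots$, and put $\lambda_*=2^{-1/3}\lambda$. For
$\kappa_0\ge0$, let $\Lambda(\kappa_0)$ be the lowest Neumann
eigenvalue on $(0,\infty)$ of
\begin{equation}\label{eq:oscillator}
 -\frac{\mathrm d^2}{\mathrm dy^2}+\frac{y^2}{16}
 +\frac{\kappa_0}{\sqrt2}\,y+\frac14 .
\end{equation}
The function $\Lambda$ is continuous and increases strictly from
$\Lambda(0)=1/2$ to $+\infty$.

\begin{theorem}[Evaluation of the wall loss]\label{thm:loss}
Assume \eqref{ass:H}. The following hold as $s\to\infty$, where
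$c_\infty$ denotes a real constant depending on $\kappa$.
\begin{enumerate}
\item[(i)] In all cases,
\[
 -\log\hP(s)=\lambda_*\int_0^s\kappa^{2/3}+O(\log s)=o(s^{1/3}).
\]
\item[(ii)] If $\int^\infty s^{-2}\kappa(s)^{-2/3}\dd s<\infty$, then
\[
 -\log\hP(s)=\lambda_*\int_0^s\kappa^{2/3}-\frac16\log\kappa(s)+c_\infty+o(1).
\]
\item[(iii)] If $\int^\infty s^{1/2}|\kappa(s)-\kappa_0s^{-3/2}|\dd s<\infty$
for some $\kappa_0\ge0$, then
\[
 -\log\hP(s)=\Lambda(\kappa_0)\log s+c_\infty+o(1).
\]
\end{enumerate}
\end{theorem}

Part (i) and Theorem~\ref{thm:global} give the formula in the abstract.
The delay along the wall is thus $O(\log t)$ if and only if
$\int_0^s\kappa^{2/3}=O(\log s)$. The exponent $1/3$ cannot be lowered,
since $\kappa(s)=s^{-1}(\log s)^{-2}$ gives a delay of order
$t^{1/3}(\log t)^{-4/3}$.

\begin{corollary}[Power-law obstacles]\label{cor:power}
Let $\cO=\{x_2\ge b(1+x_1^2)^{p/2}\}$ with $b>0$ and $p>1$. Then
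\[
 2t-X_\upsilon(t)=
 \begin{cases}
  (C_{p,b}+o(1))\,(2t)^{(2-p)/(3p)},&1<p<2,\\[1mm]
  \bigl[\frac32+\Lambda\bigl(\frac1{4\sqrt b}\bigr)\bigr]\log t
      +\mathrm{const}+o(1),&p=2,\\[1mm]
  2\log t+\mathrm{const}+o(1),&p>2,
 \end{cases}
\]
where $C_{p,b}=\frac{3p}{2-p}\lambda_*\bigl((p-1)p^{-2}b^{-1/p}\bigr)^{2/3}$.
\end{corollary}

\subsection{Proof strategy}
A path at height $n$ above the wall is longer than the wall by the
factor $1+\kappa n$. In the leading edge, this excess length acts as
the potential in \eqref{eq:fock}. The weighted equation is then close
to the product of \eqref{eq:fock} and a heat equation along the wall.
Monotonicity and Harnack's inequality control the transverse factor
without any assumption that it stays near a ground state. This is why
all regimes can be treated together.

We first trap the solution between two barriers. As in
\cite{HNRR,NRR,RRR}, they consist of a heat dipole and a smaller
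corrector. The upper barrier shows that the defect from the product
equation has a first moment that is integrable in time. Finite total
curvature is used at this point. The amplitude $a$ is then the limit of
a critical moment. Such moments are deterministic counterparts of the
derivative martingale of Lalley and Sellke~\cite{LS}. They determine
the shift in \cite{NRR}, and Wang~\cite{Wang} controls the effect of an
interface by integrating its contribution to such a moment. A sliding
argument of the kind used in \cite{BH} identifies the nonlinear
profile.

Away from the wall, we compare with circular fronts. A circular front
centered on the backward tangent at $\gamma(\sigma)$ is a Neumann
supersolution beyond $\gamma(\sigma)$, and a sum of such fronts
dominates the boundary layer. For the lower bound, one circular front
is launched from the layer into a sector of aperture of order
$1/\delta$. Finally, we evaluate $\Psi$ by projecting onto a moving
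ground state, as in \cite{MZ,BGP}.

\section{Comparison, the transverse kernel, and longitudinal profiles}
\label{sec:prelim}
The positive constants $c,C$ may depend on $\cO$, $f$ and $u_0$. We use
the standard parabolic Harnack and Schauder estimates, in the interior
and at a Neumann boundary; see \cite{Lieberman}.

\subsection{Coordinates and Gaussian bounds}
With $J=1+\kappa(s)n$, the metric is $J^2\mathrm ds^2+\mathrm dn^2$ and
\begin{equation}\label{eq:laplace}
 \Delta=J^{-2}\partial_s^2-J^{-3}\kappa'n\,\partial_s
        +\partial_n^2+\kappa J^{-1}\partial_n .
\end{equation}
The function $(1+|x|^2)^{1/2}+2\e^{-n}$ tends to infinity, has
Laplacian bounded above, and has negative $n$-derivative on the wall.
It justifies, in the usual way, comparison of $u$ with nonnegative
supersolutions on unbounded subdomains.

By \eqref{ass:H}, $\kappa(s')\asymp\kappa(s)$ for large $s$ and
$s/2\le s'\le2s$. Hence $s\kappa(s)\le C\int_s^{2s}\kappa\to0$.
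Therefore, for large $t$,
\begin{equation}\label{eq:scales}
 \frac1t\le\delta^{-2}=o(t^{-2/3}),\qquad k\le C\delta^{-3},\qquad
 |\delta'|\le\frac{C\delta}t,\qquad \int^\infty\delta^{-3}\dd t<\infty .
\end{equation}
In particular, $\delta^2$ is Lipschitz. From $|k'|\le C_0k/t$ and
$\delta^2\le t$ we also get
\begin{equation}\label{eq:confine}
 \frac{\delta'}\delta+\frac{k\delta}3
 \ge\frac12\delta^3t^{-5/2}+\frac{k\delta}6\ge c\delta^{-2}.
\end{equation}
For the last inequality, note that one of the two summands of
$\delta^{-3}$ is at least $\delta^{-3}/2$. From now on, $Y=n/\delta(t)$.

\begin{lemma}[Gaussian bounds]\label{lem:gauss}
For large $s$ and all $t>0$, $n\ge0$,
\begin{equation}\label{eq:gauss}
 u(t,s,n)\le C\exp\left[-(s-2t)-\frac14\min\{N^2/t,N\}\right],
 \qquad N=\max\{s-2t,n\}.
\end{equation}
Moreover, $u\le C_T\e^{-3(|s|+n)}$ on $[0,T]\times\overline\Omega$ for
every $T>0$.
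\end{lemma}
\begin{proof}
Let $\alpha,\beta\in[0,3]$. The function $\e^{(1+\beta^2)t-\beta n}$ is
a supersolution of the linearized problem in $\Omega$, so a fixed
multiple of it dominates $u$. Choose $s_1\ge\max\{s_0,C_0\}$ beyond the
support of $u_0$. For $s\ge s_1$,
\[
 J^{-3}|\kappa'|n\le\kappa n/J\le1-J^{-2}.
\]
By \eqref{eq:laplace}, the function
$\exp[(1+(1+\alpha)^2+\beta^2)t-(1+\alpha)s-\beta n]$ is therefore a
supersolution there. The first bound supplies the data on $s=s_1$, and
we obtain
\[
 \e^{s-2t}u\le C\exp\bigl[\alpha^2t-\alpha(s-2t)+\beta^2t-\beta n\bigr].
\]
Taking one parameter equal to $\min\{N/(2t),1\}$ and the other equal to
zero gives \eqref{eq:gauss}. The choice $\alpha=2$, $\beta=3$ at both
ends of the wall gives the last assertion.
\end{proof}

\subsection{The transverse problem}
Let $P(t,\tau)$ be the evolution operator of the equation and boundary
condition in \eqref{eq:fock}.

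\begin{lemma}[Transverse estimates]\label{lem:fock}
The following hold for sufficiently large times.
\begin{enumerate}
\item[(a)] For every $R>0$,
\begin{gather*}
 -C\delta^{-2}\le\Psi'/\Psi\le0,\qquad
 \phi+\delta|\phi_n|\le C\e^{-2Y},\\
 \phi\ge c_R\quad(Y\le R),\qquad \phi\le\e^{-n^2/(4t+1)}.
\end{gather*}
In the time unit $\delta(t)^2$, the function $\delta(t)^2\Psi'/\Psi$
has bounded $C^{1/4}$ norm on $[t-\delta(t)^2/8,t]$.
\item[(b)] For $t\ge\tau$, we have
$P(t,\tau)\e^{-n/(2\delta(\tau))}\le C\Psi(t)/\Psi(\tau)$.
\item[(c)] For fixed $T$ and $v\in C_c([0,\infty))$, there is a number
$\mathcal M_T(v)$ such that
\[
 \sup_{n\ge0}\left|\frac{P(t,T)v}{\Psi(t)}-\mathcal M_T(v)\phi(t,n)\right|
 \longrightarrow0\qquad(t\to\infty).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Replace the time integral in the Feynman--Kac formula by Riemann sums.
This writes $P(t,\tau)$ and its adjoint as limits of products of
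Neumann heat operators and multiplications by $\e^{-cn}$, $c\ge0$. Each
factor preserves nonnegative nonincreasing functions. Hence
$\psi(t,\cdot)$ is nonincreasing, and so is the kernel
$n'\mapsto P(t,\tau;0,n')$. Also, $\Psi=\max_n\psi$ is nonincreasing
in $t$.

The Neumann heat kernel at time $\tau$ equals $\cosh(nn'/(2\tau))$
times a function of $n$ and a function of $n'$. It is thus totally
positive of order two, and preserves monotonicity of the ratio of two
positive functions \cite{Karlin}. The same follows for $P$. Since the
multipliers are nonincreasing, the ratio of $\psi$ to the solution with
$k=0$ is nonincreasing in $n$. This proves $\phi\le\e^{-n^2/(4t+1)}$.

Reflect evenly in $n$, and rescale space by $\delta(t)$ and time by
$\delta(t)^2$. On $|t'-t|\le\delta(t)^2/2$, the rescaled potential is
locally bounded and Lipschitz, uniformly in $t$. Harnack's inequality
gives
\[
 \Psi(t)\le\Psi(t-\delta^2/4)\le C_R\inf_{Y\le R}\psi(t,\cdot).
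\]
The Schauder estimates then give both assertions about $\Psi'/\Psi$.
Next, by \eqref{eq:confine},
\[
 \frac{(\partial_t-\partial_n^2+kn)(\Psi\e^{-3Y})}{\Psi\e^{-3Y}}
 =\frac{\Psi'}\Psi-\frac9{\delta^2}+Y\Bigl(\frac{3\delta'}\delta+k\delta\Bigr)
 \ge\frac{cY-C}{\delta^2}.
\]
Compare on $\{Y\ge C/c\}$, using $\psi\le\Psi$ on the lateral boundary
and the Gaussian bound at the starting time. This yields
$\phi\le C\e^{-3Y}$. The gradient estimate on cylinders of radius
$\delta/(4+4Y)$ completes (a).

The left side of (b) is largest at $n=0$. Since the kernel at $n=0$ is
nonincreasing and $\phi\ge c$ for $Y\le1$, that value is at most
\[
 C\int_0^{\delta(\tau)}P(t,\tau;0,n')\dd n'
 \le C\,[P(t,\tau)\phi(\tau,\cdot)](0)=C\frac{\Psi(t)}{\Psi(\tau)}.
\]

For (c), put $q(t,\cdot)=P(t,T)v/\psi(t,\cdot)$. By positivity of $P$,
$\inf_nq$ is nondecreasing and $\sup_nq$ is nonincreasing in $t$. By
linearity and uniform approximation, it suffices to treat data for
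which $q(T,\cdot)$ is bounded, positive and nondecreasing. This
monotonicity persists, so $q(t,0)=\inf_nq$ increases to a limit
$\mathcal M_T(v)$. For fixed $t$, the solution
$[q-q(t-\delta(t)^2/4,0)]\psi$ is nonnegative from time
$t-\delta(t)^2/4$ on. Its value at $(t+\delta(t)^2/4,0)$ is
$o(\Psi(t))$. By Harnack's inequality, it is $o(\Psi(t))$ at time $t$
on $\{Y\le R\}$. The bound $\phi\le C\e^{-2Y}$ handles $Y\ge R$.
\end{proof}

We record two consequences. First, (a) and \eqref{eq:scales} give
\begin{equation}\label{eq:Psi-slow}
 \log\Psi(t)=o(t^{1/3}),\qquad
 \left|\log\frac{\Psi(t')}{\Psi(t)}\right|\le\frac{C|t'-t|}{\delta(t)^2}
 \quad(t/2\le t'\le2t).
\end{equation}
Second, the mass $I=\int\psi\dd n$ is comparable to $\delta\Psi$, and
$I'=-k\int n\psi\dd n\ge-Ck\delta I$. Hence, for large $\sigma$ and
$s\ge\sigma$,
\begin{equation}\label{eq:mass}
 \hd(s)\hP(s)\ge c\,\hd(\sigma)\hP(\sigma)
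 \exp\Bigl(-C\int_\sigma^s\kappa\hd\Bigr).
\end{equation}

\subsection{Longitudinal profiles}
For a variable $\zeta$, write $\xi=\zeta/\sqrt t$ and
$\cH=\partial_t-\partial_\zeta^2-\frac3{2t}$. Define
\[
 h(\xi)=\xi\e^{-\xi^2/4},\qquad g(\xi)=(1+\xi)^2\e^{-\xi},\qquad
 A_\pm(t,\zeta)=t^{1/2}h\pm t^{3/8}\bigl(\xi\e^{-\xi}-Mh\bigr).
\]
Since $h''+\frac\xi2h'+h=0$, we have
\[
 \pm\cH A_\pm=t^{-5/8}\left[\Bigl(2-\frac{21}8\xi+\frac12\xi^2\Bigr)\e^{-\xi}
 +\frac M8h\right].
\]
The first term in the bracket exceeds $g/3$ near $\xi=0$ and for large
$\xi$. We can therefore fix $M$, and then $\xi_0\in(0,1/2)$, so that
for $\xi\ge-\xi_0$ and $t\ge1$,
\begin{equation}\label{eq:A}
\begin{gathered}
 \pm\cH A_\pm\ge\tfrac14t^{-5/8}g,\qquad |A_\pm|\le C|\zeta|\e^{-\xi},\\
 |\partial_\zeta A_\pm|+|\partial_\zeta^2A_\pm|
 +t^{-1/2}(1+|\xi|)|A_\pm|\le Cg,\\
 |g'|+|g''|\le Cg,\qquad \xi g'\le Cg.
\end{gathered}
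\end{equation}
For $\zeta\ge0$ and large $t$, we also have $A_+\ge0$,
$A_-\le2t^{1/2}h$ and $\e^{-\zeta/2}\le g$. Both $A_\pm$ tend to
$\zeta$ locally uniformly as $t\to\infty$. For $\zeta\ge0$, set
\[
 F_+=A_++Kg,\qquad F_-=A_--Kg+K_1\e^{-\zeta/2}.
\]
In each comparison below we first take $K_1$ large, then $K\ge K_1+1$
large, and then a large starting time. Changing $K$ alters $F_+$ only
by a bounded factor. Note that
\begin{equation}\label{eq:support}
 F_->0\quad\Longrightarrow\quad
 c(K-K_1)\le\zeta\le C\sqrt{t\log t}\quad\text{and}\quad F_-\le C\zeta,
\end{equation}
with $c,C$ independent of $K$ and $K_1$.

\section{Barriers in the boundary layer}\label{sec:barriers}
Put
\[
 \zeta=s-m(t),\qquad w=\e^\zeta u,\qquad
 \mu=2-m'=\frac3{2t}-\frac{\Psi'}\Psi=O(\delta^{-2}).
\]
By \eqref{eq:laplace}, $\cN w=-Qw$ and $w_n|_{n=0}=0$, where
$Q=1-f(u)/u\in[0,C_fu]$ and
\begin{gather*}
 \cN=\partial_t-J^{-2}\partial_\zeta^2-\partial_n^2
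   -(B-\mu)\partial_\zeta-\kappa J^{-1}\partial_n+V-\mu,\\
 V=1-J^{-2}-J^{-3}\kappa'n,\qquad B=V+1-J^{-2}.
\end{gather*}
We compare $\cN$ with the separated operator
\[
 \cN_0=\partial_t-\partial_\zeta^2-\partial_n^2+k(t)n-\mu .
\]
It satisfies $\cN_0(\phi A)=\phi\,\cH A$ for every function
$A(t,\zeta)$. We work in the box
\[
 \cB=\{t\ge t_0,\quad0\le n\le t^{2/3},\quad-Y\le\zeta\le t^{2/3}\}
\]
with $t_0$ large. In $\cB$ we have $Y=o(t^{1/3})$, $kn=o(1)$ and
$\xi\ge-\xi_0$. By \eqref{eq:Psi-slow}, $|s-2t|\le|\zeta|+t^{1/3}$,
and hence
\[
 2\kappa(s)=k(t)\bigl[1+O\bigl(t^{-1/2}(1+|\xi|)\bigr)\bigr].
\]
Expand $J^{-2}$, and use $kn\le C\delta^{-2}Y$ and
$\delta^{-2}\le t^{-1/2}$. This gives $V=(1+o(1))kn$, $|B|\le Ckn$,
and, for every function $v$,
\begin{equation}\label{eq:defect}
 |(\cN-\cN_0)v|\le C\frac{(1+Y)^2}{\delta^2}
 \left(|v_{\zeta\zeta}|+|v_\zeta|+\frac{|v_n|}\delta
       +\frac{1+|\xi|}{\sqrt t}|v|\right).
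\end{equation}

\begin{proposition}[Two-sided bounds]\label{prop:bounds}
In $\cB$ we have $w\le C\e^{-Y}F_+(t,\max\{\zeta,0\})$. In
$\cB\cap\{\zeta\ge0\}$,
\begin{equation}\label{eq:two-sided}
 c(\phi A_--Cg)\le w\le C(1+\zeta)\e^{-\xi-Y}.
\end{equation}
\end{proposition}
\begin{proof}
Let $E=\e^{-Y}g(\xi)$. By \eqref{eq:A} and \eqref{eq:confine},
\begin{align*}
 \frac{\cN E}E
 &=\frac{Y\delta'}\delta-\frac{\xi g'}{2tg}-\frac{g''}{J^2tg}-\frac1{\delta^2}
   -\frac{(B-\mu)g'}{\sqrt t\,g}+\frac\kappa{J\delta}+V-\mu\\
 &\ge Y\Bigl(\frac{\delta'}\delta+\frac{k\delta}3\Bigr)-\frac C{\delta^2}
 \ge\frac{cY-C}{\delta^2}.
\end{align*}
Since $\phi$ is bounded below for bounded $Y$, it follows that
$\cN E\ge\delta^{-2}(E-C\phi g)$. Lemma~\ref{lem:fock}(a), \eqref{eq:A}
and \eqref{eq:defect} give
$|(\cN-\cN_0)(\phi A_\pm)|\le C_1\delta^{-2}E$. Thus, for $K\ge C_1$
and large $t$,
\begin{equation}\label{eq:barrier}
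 \pm\cN(\phi A_\pm\pm KE)\ge
 \Bigl(\frac14t^{-5/8}-CK\delta^{-2}\Bigr)\phi g+(K-C_1)\delta^{-2}E\ge0.
\end{equation}

Set $w^+=\phi A_++KE$. Its $n$-derivative on the wall is negative. For
$-Y\le\zeta\le0$ we have $\phi|A_+|\le CY\e^{-2Y}$, so $w^+\ge E$
throughout $\cB$ if $K$ is large. On the face $\zeta=-Y$, the bound
$u\le1$ gives $w\le\e^{-Y}\le CE$. On the faces $\zeta=t^{2/3}$ and
$n=t^{2/3}$, \eqref{eq:gauss} and \eqref{eq:Psi-slow} give
$w\le\e^{-t^{1/3}/5}$, whereas $E\ge\e^{-o(t^{1/3})}$. The initial
slice is compact. Since $\cN w\le0$, comparison yields $w\le Cw^+$.
This proves both upper bounds, because $\xi^2\le\zeta$ when
$0\le\zeta\le t^{2/3}$.

For the lower bound, work in $\zeta\ge0$ and set
\[
 Z=\e^{-\zeta/2-Y}\le E,\qquad w^-=\phi A_--KE+K_1Z\le\phi A_--E.
\]
In $\cB$ we have $\cN Z=(-\frac14+o(1))Z$. Where $w^->0$, we have
$w^-\le C\zeta\e^{-Y}$ with $C$ independent of $K$ and $K_1$. For large
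$K_1$, \eqref{eq:barrier} therefore gives
\[
 \cN w^-+C_f\e^{-\zeta}(w^-)^2\le-\frac{K_1}8Z+C\zeta^2\e^{-\zeta-Y}\le0
\]
on that set. Moreover $\partial_nw^-\ge0$ on the wall, and $w^-<0$ on
the three other lateral faces. Indeed, $A_-=0$ at $\zeta=0$, while
$\xi\ge t^{1/6}$ or $Y\ge t^{1/6}$ on the two far faces. Hence
$\epsilon\e^{-\zeta}\max\{w^-,0\}$ is a subsolution of \eqref{eq:model}
for small $\epsilon>0$. After decreasing $\epsilon$, it lies below $u$
at time $t_0$, and so at all later times.
\end{proof}

We next estimate how far $w$ is from solving the separated equation.
Choose smooth cutoffs such that $\chi_0=0$ on $(-\infty,1]$, $\chi_0=1$
on $[2,\infty)$, $\chi_1=1$ on $(-\infty,\frac14]$, and $\chi_1=0$ on
$[\frac12,\infty)$. Put
\[
 \chi=\chi_0(\zeta)\,\chi_1(\zeta t^{-2/3})\,\chi_1(nt^{-2/3}).
\]

\begin{lemma}[The defect]\label{lem:source}
For large $t$ and all $\zeta,n\ge0$,
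\[
 |\cN_0(\chi w)|\le C\e^{-Y/2}\,\Sigma(t,\zeta),\qquad
 \Sigma=(\delta^{-3}\zeta+\delta^{-2})\e^{-\xi/2}+\e^{-\zeta/2}.
\]
\end{lemma}
\begin{proof}
At a point of the support of $\chi$, take the backward parabolic
cylinder of radius
\[
 \varrho=\frac{\min\{\delta,\zeta\}}{4(1+\xi+Y)},
\]
intersected with $\{n\ge0\}$. It lies in $\cB$, and $\xi$, $Y$ and
$\log\zeta$ have bounded oscillation on it. The potential $Q$ is a
$C^1$ function of $u$ that vanishes at $u=0$. By \eqref{eq:two-sided}
and estimates on unit cylinders, $Q$ and its first derivatives are
$O(\e^{-\zeta/2})$. Together with \eqref{ass:H} and
Lemma~\ref{lem:fock}(a), this shows that the coefficients of $\cN+Q$
have bounded H\"older norms after rescaling by $\varrho$. The Schauder
estimates give
\[
 |\nabla^jw|\le C\bigl[(1+\xi+Y)(\delta^{-1}+\zeta^{-1})\bigr]^j
 \zeta\e^{-\xi-Y},\qquad j=0,1,2.
\]
Insert these bounds into \eqref{eq:defect} and absorb the powers of
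$\xi$ and $Y$ into the exponentials. We find
\[
 |(\cN-\cN_0)w|\le C(\delta^{-3}\zeta+\delta^{-2})\e^{-(\xi+Y)/2}.
\]
The absorption $Qw$ and the terms with a derivative of $\chi_0$ are
$O(\e^{-(\zeta+Y)/2})$. The terms with a derivative of $\chi_1$ are
supported where $\xi+Y\ge t^{1/6}/4$, so they are
$O(\delta^{-2}\e^{-(\xi+Y)/2})$.
\end{proof}

\section{The critical moment and inner matching}\label{sec:moment}
The first moment of the defect, weighted by $t^{-3/2}$, is integrable
in time. This fixes the amplitude of the leading edge at bounded
distance from the front.

\begin{proposition}[The leading-edge amplitude]\label{prop:edge}
There are $a>0$ and $C_*>0$ such that, for every $L>2$,
\[
 \limsup_{t\to\infty}\ \sup_{2\le\zeta\le L,\ Y\le L}|w-a\zeta\phi|\le C_*.
\]
\end{proposition}
\begin{proof}
Let $\mathsf D_\tau$ be the Dirichlet heat semigroup on $\zeta>0$. Its
kernel satisfies
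\begin{equation}\label{eq:dirichlet}
 0\le\tau^{3/2}\mathsf D_\tau(\zeta,\zeta')\le\frac{\zeta\zeta'}{\sqrt{4\pi}},
 \qquad
 \tau^{3/2}\mathsf D_\tau(\zeta,\zeta')\longrightarrow
 \frac{\zeta\zeta'}{\sqrt{4\pi}}\quad(\tau\to\infty),
\end{equation}
with locally uniform convergence. With Dirichlet data at $\zeta=0$ and
Neumann data at $n=0$, the evolution operator of $\cN_0$ is
\[
 \mathcal U(t,\tau)=\Bigl(\frac t\tau\Bigr)^{3/2}\frac{\Psi(\tau)}{\Psi(t)}\,
 \mathsf D_{t-\tau}\otimes P(t,\tau).
\]
Fix a large $T$ and let $t\ge2T$. Duhamel's formula and
Lemmas~\ref{lem:fock}(b) and \ref{lem:source} give
\begin{equation}\label{eq:duhamel}
 \bigl|(\chi w)(t)-\mathcal U(t,T)(\chi w)(T)\bigr|
 \le C\int_T^t\Bigl(\frac t\tau\Bigr)^{3/2}
 \mathsf D_{t-\tau}\Sigma(\tau,\cdot)\dd\tau .
\end{equation}
For $\tau\le t/2$, \eqref{eq:dirichlet} bounds the integrand by
\[
 C\zeta\,\tau^{-3/2}\int_0^\infty\zeta'\Sigma(\tau,\zeta')\dd\zeta'
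 \le C\zeta\bigl(\delta(\tau)^{-3}+\tau^{-7/6}\bigr).
\]
For $\tau\ge t/2$, we use
\[
 \mathsf D_\tau\zeta=\zeta,\qquad
 \mathsf D_\tau1\le\frac\zeta{\sqrt\tau},\qquad
 \int_0^\infty\mathsf D_\tau\e^{-\zeta/2}\dd\tau=4(1-\e^{-\zeta/2}).
\]
This part of the integral is thus at most
$C\zeta\bigl(\int_{t/2}^t\delta^{-3}+t^{-1/6}\bigr)+C$. By
\eqref{eq:scales}, the right side of \eqref{eq:duhamel} is at most
$\epsilon_T\zeta+C_*$, where $\epsilon_T\to0$ as $T\to\infty$ and $C_*$
does not depend on $T$.

The function $(\chi w)(T)$ has compact support. Lemma~\ref{lem:fock}(b)
and (c), \eqref{eq:dirichlet} and dominated convergence show that
$\mathcal U(t,T)(\chi w)(T)=a_T\zeta\phi+o(1)$ for bounded $\zeta$,
uniformly in $n$. The coefficient is the critical moment
\[
 a_T=\frac{\Psi(T)}{\sqrt{4\pi}\,T^{3/2}}
 \int_0^\infty\zeta'\,\mathcal M_T\bigl((\chi w)(T,\zeta',\cdot)\bigr)\dd\zeta'.
\]
Hence, for every $L>2$,
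\[
 \limsup_{t\to\infty}\ \sup_{2\le\zeta\le L,\ Y\le L}|w-a_T\zeta\phi|
 \le\epsilon_TL+C_*.
\]
Evaluate at $\zeta=L$, $n=0$ for two starting times $T,T'$, divide by
$L$, and let $L\to\infty$. This gives
$|a_T-a_{T'}|\le\epsilon_T+\epsilon_{T'}$. So $a_T$ converges to a
number $a$, which has the stated property. The lower bound in
\eqref{eq:two-sided} gives $aL+C_*\ge c(L-C)$ for all $L$. Hence $a>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wall}]
Let $t_j\to\infty$ and $0\le n_j\le R\delta(t_j)$. Along a subsequence,
$\phi(t_j,n_j)\to\phi_\infty\in[c_R,1]$. Since $\phi$ is equicontinuous
on the parabolic scale $\delta$, and $\delta\to\infty$, we have
$\phi(t_j+t,|n_j+y|)\to\phi_\infty$ locally uniformly in $(t,y)$. Set
\[
 q_j(t,\zeta,y)=u\bigl(t_j+t,\ m(t_j+t)+\zeta,\ |n_j+y|\bigr).
\]
At these points $m'\to2$, while $\kappa$, $\kappa n$ and $\kappa'n$
tend to zero. A further subsequence therefore converges locally
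uniformly to a solution $0\le q\le1$ of
\begin{equation}\label{eq:entire}
 q_t=q_{\zeta\zeta}+q_{yy}+2q_\zeta+f(q)\qquad\text{in }\R^3.
\end{equation}
By Proposition~\ref{prop:edge}, $|\e^\zeta q-a\phi_\infty\zeta|\le C_*$
for all $\zeta\ge2$. Lemma~\ref{lem:sliding} in the appendix gives
$q=U_*(\zeta-\log(a\phi_\infty))$. This proves the convergence for
bounded $\zeta$. For large $\zeta$, both terms in the theorem are
uniformly small, by \eqref{eq:two-sided} when $\zeta\le t^{2/3}$ and by
\eqref{eq:gauss} beyond. The formula for $X_\upsilon$ follows because
$\phi(t,0)=1$ and $U_*$ is strictly decreasing.
\end{proof}

\section{Circular fronts and arrival times}\label{sec:arrival}
Write
\[
 \Phi(x)=d(x)-\log\hP(\sigma)
 +\frac12\log\Bigl(1+\frac\ell{\hd(\sigma)^2}\Bigr),
 \qquad m_0(t)=2t-\frac32\log t.
\]
Since $\Phi\sim d$, Theorem~\ref{thm:global} is equivalent to
$m_0(T_\upsilon(x))=\Phi(x)+O(1)$.

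\subsection{Radial comparison functions}
Define $W(t,\zeta)=\e^{-\zeta}F_+(t,\max\{\zeta,0\})$. For large $K$ and
$t$, \eqref{eq:A} gives $|\partial_\zeta F_+|\le F_+/2$. Hence
\begin{equation}\label{eq:W}
 W(t,0)=K>1,\qquad -\frac32\le\frac{W_\zeta}W\le-\frac12,\qquad
 W\ge\e^{-(1+t^{-1/2})\zeta}\quad(\zeta\ge0).
\end{equation}
In particular, a constant factor in front of $W$ can be traded for a
bounded shift of $\zeta$.

\begin{lemma}[Circular fronts]\label{lem:radial}
Let $(r,\vartheta)$ be polar coordinates about any point. For
$\omega\ge0$ and $\Pi_0\in\R$, put
\[
 \eta=\Pi(r)-m_0(t),\qquad
 \Pi(r)=r+\frac12\log r-\frac{\omega^2}{2r}+\Pi_0 .
\]
There are $T_0,\epsilon_0>0$, independent of $\omega$ and $\Pi_0$, with
the following properties on the set where $t\ge T_0$, $\eta>0$ and
$r\ge\max\{t^{2/3},\omega^2/4\}$.
\begin{enumerate}
\item[(a)] If $\omega=0$, then $(\partial_t-\Delta-1)W(t,\eta)\ge0$.
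\item[(b)] For $0<\epsilon\le\epsilon_0$, the function
$\epsilon\cos(\omega\vartheta)\e^{-\eta}F_-(t,\eta)$ is a subsolution
of $u_t=\Delta u+f(u)$ wherever $F_->0$ and $|\omega\vartheta|<\pi/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Applied to $\cos(\omega\vartheta)\e^{-\eta}F(t,\eta)$, the operator
$\partial_t-\Delta-1$ gives $\cos(\omega\vartheta)\e^{-\eta}$ times
\[
 \cH F+(1-\Pi'^2)F_{\zeta\zeta}
 +\Bigl(2\Pi'^2-2+\frac3{2t}-\Delta\Pi\Bigr)F_\zeta
 +\Bigl(1-\Pi'^2+\Delta\Pi+\frac{\omega^2}{r^2}\Bigr)F.
\]
Here $\Pi'=1+\frac1{2r}+\frac{\omega^2}{2r^2}=1+O(r^{-1})$ and
$\Delta\Pi=r^{-1}+O(r^{-2})$. So the coefficients of $F_{\zeta\zeta}$
and $F_\zeta$ are $O(t^{-2/3})$, and that of $F$ is $O(t^{-4/3})$. For
$F=A_\pm\pm Kg$, \eqref{eq:A} shows that $\pm$ the displayed expression
is at least $(\frac14t^{-5/8}-C_Kt^{-2/3})g\ge0$. This proves (a). The
term $K_1\e^{-\eta/2}$ contributes at most $-K_1\e^{-\eta/2}/8$. By
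\eqref{eq:support}, this absorbs $C_f\e^{-\eta}F_-^2$, which proves (b).
\end{proof}

We also need the following fact. For $c>0$, there is $\tau_c$ such
that, for $t\ge1$ and large $d(x)$,
\begin{equation}\label{eq:trigger}
 u(t,x)\ge c\quad\Longrightarrow\quad T_\upsilon(x)\le t+\tau_c .
\end{equation}
Indeed, Harnack's inequality bounds $u(t+1,\cdot)$ from below on the
unit geodesic ball about $x$. As $d(x)\to\infty$, geodesic balls of
fixed radius about $x$ converge along subsequences to balls in the
plane or in a half-plane. In both limits, even reflection and the
hair-trigger effect \cite{AW} drive the solution above
$(1+\upsilon)/2$ within a fixed time.

\subsection{Bounded contact with the wall}
Fix a large $\sigma_1$ and suppose $0\le\sigma\le\sigma_1$. Take polar
coordinates about $\gamma(0)$, so that $\Phi=r+\frac12\log r+O(1)$. If
$\Pi_0$ is sufficiently negative, then $\eta>0$ and $t\ge T_0$ force
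$r$ to exceed $t$ and any prescribed constant.

By convexity, $\partial_\nu r\ge0$ on the wall. Hence
$\min\{1,W(t,\eta)\}$ with $\omega=0$ is a supersolution of
\eqref{eq:model}. By Lemma~\ref{lem:gauss} and \eqref{eq:W}, it
dominates $u$ at time $T_0$ once $\Pi_0$ is sufficiently negative. This
gives $m_0(T_\upsilon)\ge\Phi-C$.

The possible directions of the last segment of the shortest path lie in
the compact set
$\{e\in\mathbb S^1:e\cdot\nu(0)\ge0\}\cup\gamma'([0,\sigma_1])$. None
of them belongs to the recession cone of $\cO$, because the wall
contains no ray. So for large $d(x)$, a sector of fixed aperture with
axis through $x$ lies in $\Omega$ outside a fixed disc. In this sector,
use the positive part of the subsolution in Lemma~\ref{lem:radial}(b),
extended by zero to $\eta\le0$. By \eqref{eq:support}, its support at
time $T_0$ lies in a fixed compact set, so it is below $u$ for small
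$\epsilon$. Hence $u(t,x)\ge c$ when $\eta$ equals a large constant.
Now \eqref{eq:trigger} gives $m_0(T_\upsilon)\le\Phi+C$.

\subsection{The upper barrier in the shadow}
We first extend Proposition~\ref{prop:bounds} to a whole normal ray and
to all large times.

\begin{lemma}[Data on a normal ray]\label{lem:ray}
For large $T_0$ and $s$, and all $t\ge T_0$ and $n\ge0$,
\[
 u(t,s,n)\le CW\Bigl(t,\widehat\zeta+\frac y2\Bigr),\qquad
 \widehat\zeta=s-\log\hP(s)-m_0(t),\qquad y=\frac n{\hd(s)}.
\]
\end{lemma}
\begin{proof}
We may assume $\widehat\zeta+y/2>0$. Put $z=s-2t$.

Suppose that $\max\{|z|,n\}\le s^{2/3}/4$. Then
$\widehat\zeta=\zeta+o(1)$ and $y=(1+o(1))Y$. For $\zeta\ge-Y$, the
point lies in $\cB$, and Proposition~\ref{prop:bounds} gives
$u\le C\e^{-Y}W(t,\zeta)$. For $\zeta<-Y$, this inequality is trivial.
By \eqref{eq:W}, $u\le CW(t,\zeta+2Y/3)$, which suffices.

In the remaining case, let $N=\max\{z,n\}$ and $G=\min\{N^2/t,N\}$. If
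$z<-s^{2/3}/4$, then $\widehat\zeta+y/2>0$ implies $n\ge y\ge|z|$. Thus
$N\ge s^{2/3}/4$ always, and $N\ge t$ when $t\ge s$. It follows that
\[
 G\ge\frac N4\max\{s^{-1/3},t^{-1/3}\},\qquad
 G\ge\frac1{16}\max\{s,t\}^{1/3}.
\]
For large $s$ and $T_0$, \eqref{eq:scales} and \eqref{eq:Psi-slow} now
give
\[
 (1+t^{-1/2})\Bigl(\widehat\zeta+\frac y2\Bigr)
 \le z+\frac N{\sqrt t}+2|\log\hP(s)|+3\log t+\frac N{\hd(s)}\le z+\frac G4.
\]
The claim follows from \eqref{eq:gauss} and \eqref{eq:W}.
\end{proof}

Let $\sigma>\sigma_1$, with $\sigma_1$ so large that
$\int_{\sigma_1}^\infty\kappa<\pi/4$. For $j\ge1$, put
\[
 L_j=j\,\hd(\sigma)^2,\qquad x_j=\gamma(\sigma)-L_j\gamma'(\sigma),
\]
and let $r_j$ be the distance to $x_j$. On the subdomain
$\{s\ge\sigma\}$, define
\begin{gather*}
 \eta_j=\sigma-\log\hP(\sigma)+r_j-L_j+\frac12\log\frac{r_j}{L_j}
        +\frac j{16}-C_2-m_0(t),\\
 \overline u=\min\Bigl\{1,\sum_{j\ge1}W(t,\eta_j)\Bigr\}.
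\end{gather*}
This subdomain lies in front of the normal line at $\gamma(\sigma)$, so
$r_j\ge L_j$ and the series converges geometrically.

Where the sum is at most $1$, every $\eta_j$ is positive. Then
$t\le2(\sigma+r_j)$. Since $\sigma^{2/3}=o(L_1)$, this implies
$r_j\ge t^{2/3}$, so Lemma~\ref{lem:radial}(a) applies to each term. On
the wall, for $s\ge\sigma$,
\[
 (\gamma(s)-x_j)\cdot\nu(s)
 =(\gamma(s)-\gamma(\sigma))\cdot\nu(s)
  +L_j\sin\Bigl(\int_\sigma^s\kappa\Bigr)\ge0.
\]
Each term thus has nonpositive $n$-derivative there. So $\overline u$
is a supersolution for $t\ge T_0$.

On the ray $s=\sigma$, choose $j=\lfloor4y\rfloor+1$. Since
$r_j-L_j\le n^2/(2L_j)=y^2/(2j)$,
\[
 r_j-L_j+\frac12\log\frac{r_j}{L_j}+\frac j{16}
 \le\frac{y^2}j+\frac j{16}\le\frac y2+1.
\]
Lemma~\ref{lem:ray} gives $u\le\overline u$ on this ray for a large
constant $C_2$ independent of $\sigma$. At time $T_0$, we have
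$\eta_1\le2(s+n)-C_2$. Lemma~\ref{lem:gauss} and \eqref{eq:W} then give
$u\le\overline u$ there too, after increasing $C_2$. By comparison,
$u\le\overline u$ for all $s\ge\sigma$ and $t\ge T_0$.

At $x=\gamma(\sigma)+\ell\gamma'(\sigma)$ we have $r_j=L_j+\ell$. Hence
\[
 \eta_j\ge\Phi(x)-m_0(t)+\frac j{16}-\frac12\log j-C_2.
\]
Summing with \eqref{eq:W} yields $u(t,x)\le CW(t,\Phi(x)-m_0(t))$.
Lemma~\ref{lem:gauss} excludes arrival before $T_0$. We conclude that
$m_0(T_\upsilon(x))\ge\Phi(x)-C$.

\subsection{The lower barrier in the shadow}
Again let $\sigma>\sigma_1$, and put $\theta(s)=\int_\sigma^s\kappa$.
Let $s_*$ be the first $s>\sigma$ with $\theta(s)\hd(s)=1$. It exists
because $\kappa>0$ and $\hd\to\infty$. Write $\delta_*=\hd(s_*)$ and
$L=\delta_*^2\le s_*/2$.

For $\sigma\le s\le s_*$, we have
$\kappa(s)(s-\sigma)\le C\theta(s)\le C/\hd(s)$ and
$s^{-3/2}(s-\sigma)\le C/\hd(s)$. Adding these inequalities gives
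\begin{equation}\label{eq:departure}
 s-\sigma\le C\hd(s)^2\qquad(\sigma\le s\le s_*).
\end{equation}
Since $\hd^2$ is Lipschitz, $\hd\le C\delta_*$ on $[\sigma,s_*+L]$.
Also $\theta(s_*+L)\le C/\delta_*$. Thus \eqref{eq:mass} gives
\begin{equation}\label{eq:no-loss}
 \hd(s)\hP(s)\ge c\,\hd(\sigma)\hP(\sigma)\qquad(\sigma\le s\le s_*+L).
\end{equation}

The tangent ray from $\gamma(\sigma)$ passes above $\gamma(s)$ at a
height $n\le(s-\sigma)\tan\theta(s)$. By \eqref{eq:departure}, this is
at most $C\hd(s)$ for $s\le s_*$. Let $x_*$ be the point of the ray
above $\gamma(s_*)$. Take polar coordinates about $x_*$, with
$\vartheta=0$ along the ray. The sector
\[
 S=\{|\vartheta|<1/\delta_*\}
\]
lies on the outer side of the tangent line at $\gamma(s_*)$, and hence
in $\Omega$. For $r\le L$, its rays make an angle $O(1/\delta_*)$ with
$\gamma'(s)$. Along them, $\mathrm dn/\mathrm dr=O(\delta_*^{-1})$ and
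$\mathrm ds/\mathrm dr=1-O(\delta_*^{-2})$. Therefore
\begin{equation}\label{eq:sector}
 n\le C\delta_*,\qquad s_*+r-C\le s\le s_*+r
 \qquad\text{on }S\cap\{r\le L\}.
\end{equation}

Suppose first that $x$ lies on the tangent ray before it crosses the
arc $S\cap\{r=L\}$. Its coordinates satisfy $n\le C\hd(s)$,
$s\le\min\{d(x),s_*+L\}$ and $\hd(s)^2\le\hd(\sigma)^2+C\ell$.
Theorem~\ref{thm:wall} gives $u(t,x)\ge c$ at the time when $m(t)=s$.
By \eqref{eq:Psi-slow} and \eqref{eq:no-loss}, that time satisfies
\[
 m_0(t)=s-\log\hP(s)+O(1)\le\Phi(x)+C.
\]

For the remaining points, take $\omega=\pi\delta_*/2$. In
$S\cap\{r\ge L\}$, let $\underline u$ be the positive part of the
subsolution in Lemma~\ref{lem:radial}(b), extended by zero to
$\eta\le0$, with
\[
 \eta=s_*-\log\hP(s_*)+r+\frac12\log\frac rL-\frac{\omega^2}{2r}-m_0(t).
\]
Here $r\ge\omega^2/4$. As in the preceding subsection, $\eta>0$ implies
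$t\le2(s_*+r)$, and so $r\ge t^{2/3}$. By \eqref{eq:support},
$\underline u$ vanishes at time $T_0$ if $\sigma_1$ is large. It also
vanishes on the sides of the sector.

Consider a point of the arc $r=L$ at a time when $\underline u>0$
there. By \eqref{eq:support}, \eqref{eq:sector} and
\eqref{eq:Psi-slow}, its wall coordinates satisfy $Y\le C$ and
$|\zeta-\eta|\le C$, with $C$ independent of $K$. For large $K$, it
belongs to $\cB\cap\{\zeta\ge0\}$. Since $\phi\ge c$ there and
$|\partial_\zeta A_-|\le Cg$, \eqref{eq:two-sided} gives
\[
 u\ge c\,\e^{-\eta}\bigl[A_-(t,\eta)-C_3\,g(\eta/\sqrt t)\bigr],
\]
where $C_3$ does not depend on the constant $K$ used in $\underline u$.
Take $K\ge K_1+C_3$ and $\epsilon\le c$. Then $\underline u\le u$ on
the arc, and hence in the whole truncated sector.

It follows that $u(t,x)\ge c$ when $\eta$ equals a large constant. At
$x$ we have $s_*+r\le d(x)$ and $r\le\ell$. By \eqref{eq:no-loss}, this
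time again satisfies $m_0(t)\le\Phi(x)+C$. In both cases,
\eqref{eq:trigger} gives $m_0(T_\upsilon(x))\le\Phi(x)+C$.
Theorem~\ref{thm:global} is proved.

\section{The sharp curvature coefficient}\label{sec:loss}
\subsection{Proof of Theorem~\ref{thm:loss}}
Let $\varphi_0(y)=\Ai(y-\lambda)$. It is positive on $[0,\infty)$ and
satisfies $-\varphi_0''+y\varphi_0=\lambda\varphi_0$ and
$\varphi_0'(0)=0$. Note that
\[
 \lambda\int_0^{s/2}k^{2/3}\dd t=\lambda_*\int_0^s\kappa^{2/3}.
\]

For (i), put $\beta=(k+t^{-3/2})^{-1/3}\asymp\delta$, $y=n/\beta$ and
$I_0=\int\psi\varphi_0(y)\dd n$. Lemma~\ref{lem:fock}(a) gives
$I_0\asymp\delta\Psi$ and
\[
 I_0'=-\frac\lambda{\beta^2}I_0+t^{-3/2}\int n\psi\varphi_0\dd n
      -\frac{\beta'}\beta\int\psi\,y\varphi_0'\dd n
     =\bigl(-\lambda k^{2/3}+O(t^{-1})\bigr)I_0 .
\]
Integrating and using \eqref{eq:Psi-slow} proves (i).

Under the hypothesis of (ii), \eqref{ass:H} implies
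$s^{3/2}\kappa(s)\to\infty$. We may then take
$\beta=k^{-1/3}\asymp\delta$, and write
\[
 \tau=\int_0^tk^{2/3},\qquad y=n/\beta,\qquad
 \psi=\beta^{-1/2}\e^{-\lambda\tau}q(\tau,y).
\]
For large times this gives
\begin{equation}\label{eq:perturbed}
 q_\tau=-\mathcal Aq+\varepsilon(\tau)\mathcal Sq,
\end{equation}
with $\mathcal A=-\partial_y^2+y-\lambda$,
$\mathcal S=y\partial_y+\frac12$ and $\varepsilon=\beta\beta'$. Here
$\mathcal S$ is skew-symmetric on $L^2(0,\infty)$, and
\[
 \int^\infty\varepsilon^2\dd\tau=\int^\infty\beta'^2\dd t
 \le C\int^\infty t^{-2}k^{-2/3}\dd t<\infty.
\]

Under the hypothesis of (iii), \eqref{ass:H} implies
$\kappa=O(s^{-3/2})$, so $\delta\asymp\sqrt t$. Write instead
\[
 \tau=\log t,\qquad y=n/\sqrt t,\qquad
 \psi=t^{-\Lambda(\kappa_0)}\e^{-y^2/8}q(\tau,y).
\]
Then \eqref{eq:perturbed} holds with $\mathcal A$ equal to
\eqref{eq:oscillator} minus $\Lambda(\kappa_0)$, with $\mathcal S$ the
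multiplication by $y$, and with
$\varepsilon=\kappa_0/\sqrt2-t^{3/2}k\in L^1(\mathrm d\tau)$. The
Gaussian bound in Lemma~\ref{lem:fock}(a) gives
$q(\tau,y)\le q(\tau,0)\e^{-y^2/16}$.

In both cases, the Neumann operator $\mathcal A$ has a positive
normalized ground state $\varphi$ with eigenvalue zero, and a spectral
gap. Put $\alpha(\tau)=\langle q,\varphi\rangle$. By
Lemma~\ref{lem:fock}(a),
\[
 \alpha\asymp q(\tau,0),\qquad \|q\|_2+\|\mathcal Sq\|_2\le C\alpha .
\]
The function $\rho=q/\alpha-\varphi$ is orthogonal to $\varphi$, and
$\|\rho_\tau+\mathcal A\rho\|_2\le C|\varepsilon|$. Hence, for a fixed
large $\tau_0$,
\[
 \|\rho(\tau)\|_2\le C\e^{-c\tau}
 +C\int_{\tau_0}^\tau\e^{-c(\tau-\tau')}|\varepsilon(\tau')|\dd\tau'.
\]
So $\|\rho\|_2\to0$, and in case (ii) this norm is square integrable in
$\tau$. Now
\[
 (\log\alpha)'=\varepsilon\,\langle\mathcal Sq,\varphi\rangle/\alpha .
\]
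In case (iii), the right side is $O(|\varepsilon|)$. In case (ii),
skew-symmetry turns it into
$-\varepsilon\langle\rho,\mathcal S\varphi\rangle$. Both are
integrable, so $\alpha$ has a finite positive limit. The gradient bound
in Lemma~\ref{lem:fock}(a) upgrades $\|\rho\|_2\to0$ to
$\rho(\tau,0)\to0$. Thus $q(\tau,0)$ has a finite positive limit, which
proves (ii) and (iii). \qed

\subsection{Proof of Corollary~\ref{cor:power}}
Let $H(x_1)=b(1+x_1^2)^{p/2}$. Then $\kappa=H''(1+H'^2)^{-3/2}$ and
$\mathrm ds/\mathrm dx_1=(1+H'^2)^{1/2}$. For large $x_1$, we have
$\mathrm ds/\mathrm dx_1\asymp s/x_1$, and each differentiation of
these two expressions gains a factor $1/x_1$. This proves
\eqref{ass:H}. Moreover,
\[
 \kappa(s)\sim(p-1)p^{-2}b^{-1/p}s^{1/p-2}.
\]
For $p=2$, the relative error is $O(s^{-1}\log s)$. Apply
Theorem~\ref{thm:wall} together with Theorem~\ref{thm:loss}. Use part
(ii) if $p<2$, part (iii) with $\kappa_0=1/(4\sqrt b)$ if $p=2$, and
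part (iii) with $\kappa_0=0$ if $p>2$. \qed

\section{General diffusivity and growth rate}\label{sec:scaling}
Consider $u_t=D\Delta u+rf(u)$, with $D,r>0$ and $f$ satisfying
\eqref{ass:K}. Measuring time in units of $1/r$ and length in units of
$\sqrt{D/r}$ reduces this equation to \eqref{eq:model} and preserves
\eqref{ass:H}. In the original variables, the curvature law reads
\[
 2\sqrt{Dr}\;T_\upsilon(x)=d(x)
 +\lambda\Bigl(\frac D{2r}\Bigr)^{1/3}\int_0^\sigma\kappa^{2/3}\dd s
 +O(\log d(x)).
\]
The algebraic term depends on the reaction only through its slope at
zero.

\section{Further questions}\label{sec:questions}
Our results concern planar obstacles satisfying \eqref{ass:H}. This
excludes walls whose curvature concentrates near sparse points, such as
infinite convex polygons. Equation \eqref{eq:fock} still makes sense
when $\kappa$ is a measure, and one may ask whether it still locates
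the front.

Outside the boundary layer, we have determined the arrival time only up
to $O(1)$. Identifying that term would require the directional
amplitude of the front that leaves the wall.

In higher dimensions, a shortest path follows a geodesic of the wall.
The heat-kernel expansion of \cite{Hsu} suggests replacing $\kappa$ by
the normal curvature of that geodesic. The logarithmic terms should
then also reflect the spreading of neighboring geodesics.

\appendix
\section{Entire solutions with a prescribed leading edge}\label{app:sliding}
The next lemma is a variant of the Liouville theorem of Berestycki and
Hamel~\cite{BH} for solutions trapped between two planar fronts. We
give the proof under \eqref{ass:K}.

\begin{lemma}\label{lem:sliding}
Let $0\le q\le1$ solve \eqref{eq:entire}. Suppose that
$\e^\zeta q/\zeta\to\alpha>0$ as $\zeta\to+\infty$, uniformly in
$(t,y)$. Then $q=U_*(\zeta-\log\alpha)$.
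\end{lemma}
\begin{proof}
For each large $\zeta_0$, the function $q$ has a positive lower bound
on $|\zeta-\zeta_0|\le1$. Let $v$ solve $v_t=\Delta v+f(v)$ in $\R^2$,
starting from a nonzero bump below that bound and supported in the unit
disc. Comparison in the frame at rest gives
\[
 q(t,\zeta,y)\ge v\bigl((\zeta_0-\zeta)/2,0\bigr)\qquad(\zeta<\zeta_0).
\]
Hence $q$ is bounded away from zero on bounded ranges of $\zeta$. By
\cite{AW}, it also tends to $1$ uniformly as $\zeta\to-\infty$.

Let $q_1,q_2$ be two solutions as in the statement, with the same
$\alpha$. Write $q_1^\tau=q_1(t,\zeta+\tau,y)$ and fix $\tau_0>0$.
Choose $L$ so large that $q_1^\tau\le q_2$ on $\zeta\ge L$ for all
$\tau\ge\tau_0$, and that $f'\le-c<0$ on $[q_2,1]$ whenever
$\zeta\le-L$. Suppose that $q_1^\tau\le q_2$ on the strip
$|\zeta|\le L$. On $\zeta<-L$, the positive part of $q_1^\tau-q_2$ is
then a bounded entire subsolution for
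$\partial_t-\Delta-2\partial_\zeta+c$ with zero boundary values. It
vanishes, so $q_1^\tau\le q_2$ everywhere.

The inequality on the strip holds for all large $\tau$. Let
$\tau_*\ge\tau_0$ be the least number such that it holds for every
$\tau\ge\tau_*$. If $\tau_*>\tau_0$, uniform gradient bounds show that
the infimum of $q_2-q_1^{\tau_*}$ on the strip is zero. Translating in
$(t,y)$ and passing to the limit, we obtain two ordered solutions that
touch. By the strong maximum principle, they agree at all earlier
times. This is impossible, since their leading coefficients are
$\alpha$ and $\alpha\e^{-\tau_*}$. Thus $\tau_*=\tau_0$.

Letting $\tau_0\downarrow0$ gives $q_1\le q_2$, and symmetry gives
equality. Take $q_1=q$ and $q_2=U_*(\cdot-\log\alpha)$.
\end{proof}

\end{document}
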